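\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,enumerate,times,hyperref}

\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Nset}{\mathbb{N}}
\newcommand{\Qset}{\mathbb{Q}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Tset}{\mathbb{T}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\rmi}{{\rm i}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\Order}{\mathop{\rm O}\nolimits}
\newcommand{\order}{\mathop{\rm o}\nolimits}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\Gal}{\mathop{\rm Gal}\nolimits}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
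\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{theoremA}{Theorem A}

\begin{document}

\title[Galois symmetry and rigidity of resonant caustics]
{Galois symmetry and rigidity of resonant caustics in perturbed circular billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $q_0$, a billiard table that is sufficiently $C^8$-close to a circle and has resonant caustics of rotation numbers $1/q$ for all $q \ge q_0$ is an ellipse.
A non-elliptic polynomial deformation of the circle with rational coefficients preserves only finitely many resonant caustics.
The main tool is a Galois symmetry of the set of persistent caustics, which reduces both statements to the recently solved Birkhoff conjecture for foliated collars.
\end{abstract}

\maketitle

\section{Introduction}

This work has two aims.
The first is to show that, near the circle, ellipses are the only billiard tables with resonant caustics of rotation numbers $1/q$ for all large $q$, however many of the first periods are left out.
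The second is to find out how many resonant caustics survive a given deformation of the circle, such as $x^2+y^2+\epsilon y^n=1$.

Our starting point is the high-order perturbation theory of Koudjinan and Ram{\'\i}rez-Ros~\cite{KR}.
It explains why both problems are hard.
Under the relevant deformations, a caustic of period $q$ cannot break before an order proportional to $q$, and the obstruction at that order is only known through a long recursion.
We never evaluate these obstructions.
We use instead that their coefficients lie in cyclotomic fields.

An \emph{oval} is a closed convex curve whose support function $h$ is at least $C^8$ and satisfies $h+h''>0$.
It has a \emph{$p/q$-resonant caustic} when its billiard map has an invariant essential curve made of periodic points of rotation number $p/q$.
The envelope of the corresponding lines need not be smooth or convex.
Rotation numbers are irreducible fractions in $(0,1)$, and $q$ is the \emph{period}.
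The numbers $p/q$ and $1-p/q$ describe the two orientations of the same caustic.

The Birkhoff conjecture asserts that integrable convex billiards are ellipses.
Bialy~\cite{Bialy} treated the case in which the whole phase space is foliated by essential invariant curves, and Bialy and Mironov~\cite{BM22} treated centrally symmetric tables foliated up to a $1/4$-resonant caustic.
The following version was obtained in two recent preprints.

\begin{theoremA}[\cite{OAI1,OAI2}]
Let $\Gamma$ be a $C^\infty$ oval.
If a full annular neighborhood of the grazing circle in its phase cylinder is continuously foliated by essential curves, each of them invariant under the billiard map, then $\Gamma$ is an ellipse.
\end{theoremA}

A stronger form of the conjecture only asks for the resonant caustics of rotation numbers $1/q$ with $q \ge q_0$.
They form a discrete sequence, so Theorem~A does not apply.
See~\cite[\S 4.2]{BMMT} for related questions.
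The case $q_0=3$ was solved near ellipses of small eccentricity by Avila, De~Simoi and Kaloshin~\cite{ADK}, and near any ellipse by Kaloshin and Sorrentino~\cite{KS}.

The published results that omit the first periods compensate with other rotation numbers.
Huang, Kaloshin and Sorrentino~\cite{HKS} assume all caustics with $p/q<1/q_0$, and their result is conditional when $q_0>5$.
Koval~\cite{Koval} allows any $q_0$ near almost every ellipse, using the numbers $1/q$ together with finitely many further rational numbers.
Huang~\cite{Huang} uses all rational numbers in an arbitrary interval, near a non-circular ellipse.
These proofs rest on the linearized problem at a non-circular ellipse.
At the circle that problem is degenerate, since the perturbation $\cos n\psi$ satisfies the first-order persistence condition of~\cite{RR} for every period $q>n$.
Our main result covers a full neighborhood of the circle and needs no other rotation number.

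\begin{theorem}
\label{thm:Local}
For every $q_0\ge 3$ there is $r>0$ with the following property.
If an oval satisfies $\|h-1\|_{C^8}<r$ and has a $1/q$-resonant caustic for every $q\ge q_0$, then it is an ellipse.
\end{theorem}

We deduce it from a result on deformations, in which the numerators are arbitrary and there is no smallness assumption.

\begin{definition}
\label{defi:Deformation}
An \emph{analytic deformation} of the unit circle is a family of ovals $\Gamma_\epsilon$, with $\epsilon$ in an open interval $J\ni 0$, whose support function is real-analytic on $\Tset\times J$, $\Tset = \Rset/2\pi\Zset$, and has the expansion
\[
h(\psi;\epsilon)=1+\sum_{j\ge 1}\epsilon^j h_j(\psi).
\]
The $p/q$-resonant caustic \emph{persists} when $\Gamma_\epsilon$ has such a caustic for all $\epsilon$ in some neighborhood of zero, which may depend on $p/q$.
The deformation is \emph{polynomial with rational coefficients} when there is $n$ such that every $h_j$ is a rational linear combination of the functions $\cos l\psi$ and $\sin l\psi$ with $l\le nj$.
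\end{definition}

\begin{theorem}
\label{thm:Deformation}
Let $\Gamma_\epsilon$ be an analytic deformation of the unit circle.
If for every large enough $q$ some resonant caustic of period $q$ persists, then $\Gamma_\epsilon$ is an ellipse for all $\epsilon\in J$.
\end{theorem}

Under an arithmetic hypothesis, any infinite set of caustics is enough.

\begin{theorem}
\label{thm:Rational}
Let $\Gamma_\epsilon$ be an analytic deformation of the unit circle that is polynomial with rational coefficients.
If infinitely many resonant caustics persist, then $\Gamma_\epsilon$ is an ellipse for all $\epsilon\in J$.
\end{theorem}

\begin{corollary}
\label{cor:Monomial}
Let $n\ge 3$.
The deformation $x^2+y^2+\epsilon y^n=1$ breaks all but finitely many resonant caustics.
If $\epsilon$ is small and transcendental, this oval has only finitely many resonant caustics.
\end{corollary}

The experiments in~\cite{MRT} suggest that these deformations break every resonant caustic, at an order predicted in~\cite{KR}.
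Corollary~\ref{cor:Monomial} confirms the breakup with finitely many possible exceptions.
It does not identify the order.

Let us describe the idea.
An automorphism of $\Cset$ acts on the Taylor--Fourier coefficients of a deformation.
It turns a persistent caustic with multiplier $\zeta=\rme^{2\pi\rmi p/q}$ into a persistent caustic of a conjugate formal deformation, with a conjugate multiplier.
The persistence equations are so redundant that those whose periods are multiples of a large prime power can be dropped.
This forces the set of persistent multipliers of the \emph{original} deformation to be invariant under an open subgroup of the Galois group.
So caustics near the boundary produce caustics all over the phase space, and some of them accumulate on the separatrix of a broken resonance.
We show that the billiard is integrable near that separatrix.
A second use of the symmetry spreads this integrability to all but finitely many rotation numbers.
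Theorem~A is only used at that point, to identify the table.

Algebraic properties of roots of unity were used in~\cite{Cyr,Koval} to prove that certain coefficients and determinants do not vanish.
As far as we know, the Galois action on the nonlinear problem has not been used before.
For the co-preservation of two resonant caustics under deformations of the circle, see~\cite{Zhang,KK}.

Section~\ref{sec:Graphs} recalls how invariant curves of periodic points depend on parameters, and Section~\ref{sec:Obstructions} defines the obstructions to their persistence.
The Galois symmetry is proved in Section~\ref{sec:Galois} and the integrability near a separatrix in Section~\ref{sec:Separatrix}.
Theorems~\ref{thm:Deformation} and~\ref{thm:Rational} are proved in Section~\ref{sec:Rigidity}, and Theorem~\ref{thm:Local} in Section~\ref{sec:Local}.
Section~\ref{sec:Open} lists some open problems.
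Two technical lemmas are proved in the appendices.

\section{Periodic graphs in analytic families}
\label{sec:Graphs}

We use the coordinates of Bialy and Mironov~\cite{BM17}, in the notation of~\cite{KR}.
The oriented line $x\cos\varphi+y\sin\varphi=\lambda$ has coordinates $(\varphi,\lambda)$.
The billiard map $f(\varphi,\lambda)=(\varphi_1,\lambda_1)$ is given by
\begin{equation}
\label{eq:Map}
\lambda=h(\psi)\cos\theta-h'(\psi)\sin\theta,\qquad
\lambda_1=h(\psi)\cos\theta+h'(\psi)\sin\theta,
\end{equation}
where $\psi=(\varphi_1+\varphi)/2$ and $\theta=(\varphi_1-\varphi)/2\in(0,\pi)$.
It is an area-preserving twist map of the cylinder $-h(\varphi+\pi)<\lambda<h(\varphi)$.
We use the same letter for its lift, and we denote the deck translation by $T$.

A point is \emph{$p/q$-periodic} when $f^q$ and $T^p$ coincide at it.
A \emph{$p/q$-periodic graph} is an invariant continuous graph made of such points.
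The lift extends continuously to the boundary.
It is the identity on the \emph{grazing circle} $\lambda=h(\varphi)$ and it equals $T$ on the other boundary circle.
Hence the $p/q$-periodic points stay away from the boundary, and so do the invariant graphs with rotation numbers in a compact subset of $(0,1)$.
This is uniform in compact families of analytic ovals.

By Birkhoff's theorem, an essential invariant curve of an area-preserving twist map is a graph.
Its Lipschitz constant is bounded in terms of the twist and the $C^1$ norm of the map.
This also applies to a map that is only defined on an annulus around the curve, because such a map extends to a twist map of the cylinder; see~\cite{MF}.
Thus, resonant caustics are the same as periodic graphs.

The next lemma is essentially contained in~\cite{AMS,FS}.
We prove it because we need it with two parameters.

\begin{lemma}
\label{lem:Continuation}
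Let $f_s$ be an analytic family of area-preserving twist maps, with $s$ in an open subset of $\Rset^l$.
Suppose that $s_j\to s_*$ and that the maps $f_{s_j}$ have $p/q$-periodic graphs contained in a fixed compact subset of the domain of $f_{s_*}$.
Then there is an analytic function $\Phi(x,s)$, defined for all angles $x$ and all $s$ near $s_*$, such that:
\begin{enumerate}[a)]
\item $\Phi(\cdot,s_j)\equiv 0$ for infinitely many $j$; and
\item $f_s$ has a $p/q$-periodic graph whenever $\Phi(\cdot,s)\equiv 0$.
\end{enumerate}
In particular, if $s$ runs over an interval and the periodic graphs stay in compact sets locally uniformly in $s$, then the set of parameters with a $p/q$-periodic graph is either discrete in the interval or equal to it.
\end{lemma}

\begin{proof}
A subsequence of the graphs converges to a Lipschitz periodic graph $C$ of $f_{s_*}$.
Write $f_s^qT^{-p}(x,y)=(x_q,y_q)$ and assume that the twist is positive.
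For almost every point of $C$, the graph has a tangent at all points of its orbit.
The cones spanned by the upward vertical and the forward tangent are mapped into each other along that orbit.
The first iterate gives the vertical a horizontal component that is bounded from below.
Each later iterate multiplies that component by at least a fixed positive factor, since $f_{s_*}$ is bi-Lipschitz on $C$.
So $\partial x_q/\partial y$ has a positive lower bound almost everywhere on $C$, and then everywhere.

By the implicit function theorem, the solutions of $x_q=x$ near $C$ form an analytic graph $y=g(x,s)$.
Set $\Phi=y_q-y$ on this graph.
Then a) is clear.
If $\Phi(\cdot,s)\equiv0$, the graph is the set of all $p/q$-periodic points near $C$, so it is invariant.
This proves b).
With one parameter, a) and b) show that the accumulation points of the set of parameters form an open set, which is also closed.
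\end{proof}

\section{Persistence to all orders in deformed circles}
\label{sec:Obstructions}

Translations and scalings do not affect resonant caustics.
They also preserve the class of polynomial deformations with rational coefficients, when they are used to obtain the following normalization.

\begin{enumerate}
\item[({\bf H})]
$\Gamma_\epsilon$ is an analytic deformation of the unit circle.
The Fourier coefficients of its support function satisfy $\hat h_0(\epsilon)\equiv1$ and $\hat h_{\pm1}(\epsilon)\equiv0$, and $h\not\equiv1$.
\end{enumerate}

We denote by $\cP$ the set of rotation numbers of the persistent caustics, and we identify $p/q$ with the root of unity $\zeta=\rme^{\rmi\omega}$, where $\omega=2\pi p/q$.

Following~\cite{KR}, let $\tau$ be the shift $t\mapsto t+\omega$ acting on functions, and set
\[
\sigma=\tau+1,\qquad \delta=\tau-1,\qquad \mu=(1+\tau+\cdots+\tau^{q-1})/q.
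\]
The average $\mu$ is the projection onto the harmonics in $q\Zset$, and $\delta$ is invertible on its kernel.
By~\eqref{eq:Map}, the sequences $\varphi(t+j\omega)$ are billiard orbits if and only if
\begin{equation}
\label{eq:Difference}
\sigma\{h'\circ\psi\cdot\sin\theta\}-\delta\{h\circ\psi\cdot\cos\theta\}=0,
\qquad \psi=\sigma\{\varphi\}/2,\quad \theta=\delta\{\varphi\}/2.
\end{equation}

Let us write this equation over the field $\Qset(\zeta)$.
Set $z=\rme^{\rmi t}$ and $D=z\,{\rm d}/{\rm d}z$, so that $\tau\{a\}(z)=a(\zeta z)$.
We view $h$ as a function of $\rme^{\rmi\psi}$.
Put $\varphi=t-\omega/2-\rmi\xi$ and
\[
U=z\rme^{\sigma\{\xi\}/2},\qquad
S=\frac{\zeta\rme^{\delta\{\xi\}/2}-\rme^{-\delta\{\xi\}/2}}{\zeta-1},\qquad
C=\frac{\zeta\rme^{\delta\{\xi\}/2}+\rme^{-\delta\{\xi\}/2}}{\zeta-1}.
\]
The left-hand side of~\eqref{eq:Difference} is $\rmi\sin(\omega/2)\,\cE$, where
\begin{align}
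\cE&=\sigma\{(Dh)(U)S\}-\delta\{h(U)C\} \notag\\
&=\sigma\{Dh\}-\frac{\zeta+1}{\zeta-1}\delta\{h\}-\frac12\delta^2\{\xi\}+\cdots.
\label{eq:Linear}
\end{align}
The dots denote terms of degree at least two in $(h-1,\xi)$.
Hence there is a unique formal series $\xi=\Order(\epsilon)$ such that
\begin{equation}
\label{eq:LS}
\mu\{\xi\}=0,\qquad \cE=\mu\{\cE\}.
\end{equation}
With this $\xi$, we define the \emph{obstructions}
\[
\cO_n(h;\zeta)=[z^n]\big(h(U)S\big),\qquad n\in q\Zset\setminus\{0\},
\]
where $[z^n]$ extracts a Fourier coefficient.

The same construction applies to the universal series $h=1+\sum_{|j|\ge2}X_jz^j$, by recursion on the degree in the indeterminates $X_j$.
The \emph{weight} of a monomial $X_{j_1}\cdots X_{j_s}$ is $j_1+\cdots+j_s$.

\begin{lemma}
\label{lem:Obstructions}
The obstructions have the following properties.
\begin{enumerate}[a)]
\item $\cE=2D\mu\{h(U)S\}$. So $\cE=0$ if and only if all obstructions vanish.
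\item $\partial\cO_n/\partial X_j=[z^n](U^jS)$.
\item $\cO_n(X;\zeta)$ is a formal series over $\Qset(\zeta)$ with linear part $X_n$, and all its monomials have weight $n$. Applying an automorphism $g$ of $\Cset$ to its coefficients gives $\cO_n(X;g\zeta)$.
\item The exchange $X_j\leftrightarrow X_{-j}$ turns $\cO_n(X;\zeta)$ into $\cO_{-n}(X;\zeta^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\partial$ be $D$ or $\partial/\partial X_j$.
The terms of $\partial(h(U)S)$ that contain $\partial\xi$ add up to
\[
\tfrac12(Dh)(U)S\,\sigma\{\partial\xi\}+\tfrac12h(U)C\,\delta\{\partial\xi\}.
\]
By summation by parts, their average is $\frac12\mu\{\cE\,\tau\{\partial\xi\}\}$.
This equals $\frac12\cE\mu\{\partial\xi\}=0$ by~\eqref{eq:LS}.
If $\partial=\partial/\partial X_j$, the remaining term is $U^jS$, which gives b).
If $\partial=D$, it is $(Dh)(U)S$, whose average is $\mu\{\cE\}/2=\cE/2$.
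This gives a).

The recursion only uses rational operations over $\Qset(\zeta)$, and it always multiplies a monomial of weight $n$ by $z^n$.
Together with b), this proves c).
Finally, the substitution $(z,\zeta,\xi)\mapsto(z^{-1},\zeta^{-1},-\xi)$ preserves~\eqref{eq:LS} and $h(U)S$, which proves d).
\end{proof}

\begin{proposition}
\label{prop:Equivalence}
Under {\rm({\bf H})}, the following statements are equivalent.
\begin{enumerate}[a)]
\item $\Gamma_\epsilon$ has a $p/q$-resonant caustic for all $\epsilon\in J$.
\item It has one for a set of parameters with an accumulation point in $J$.
\item $\cO_n(h;\zeta)=0$ in $\Cset[[\epsilon]]$ for all $n\in q\Zset\setminus\{0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:Continuation} shows that a) and b) are equivalent.
For small $\epsilon$, all $p/q$-periodic points are close to the circle $\lambda=\cos(\omega/2)$.
Let $g$ and $\Phi$ be the functions built at this circle in the proof of that lemma.

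If a) holds, the periodic graph is the graph of $g$, and $f$ induces on it a circle map $R$ that is analytic in $(\varphi,\epsilon)$.
As in~\cite[Theorem~4]{KR}, the parameter $t=\omega/2+q^{-1}\sum_{j=0}^{q-1}(R^j(\varphi)-j\omega)$ conjugates $R$ to the shift by $\omega$.
Its inverse solves~\eqref{eq:Difference} with $\mu\{\xi\}=0$, so c) holds.

If c) holds, then $\cE=0$, and we get a formal curve of $p/q$-periodic points.
It is the Taylor series of the graph of $g$, by uniqueness in the formal implicit function theorem.
So $\Phi$ vanishes to all orders in $\epsilon$, and b) holds.
\end{proof}

\section{Galois symmetry of persistent caustics}
\label{sec:Galois}

Let $\Qset_M$ be the $M$-th cyclotomic field and let $\Qset_\infty$ be the union of these fields.
We say that $\cP$ is \emph{$M$-symmetric} when it is invariant under $\Gal(\Qset_\infty/\Qset_M)$.
This means that $p/q\in\cP$ implies $p'/q\in\cP$ for every irreducible fraction $p'/q$ with $p'\equiv p$ modulo $\gcd(q,M)$.

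We use a standard fact.
If $F\subset\Cset$ is a finitely generated field, then $F\cap\Qset_\infty\subset\Qset_{M_0}$ for some $M_0$, and every element of $\Gal(\Qset_\infty/\Qset_{M_0})$ extends to an automorphism of $\Cset$ that fixes $F$.

In this section we assume the following hypothesis.

\begin{enumerate}
\item[({\bf H'})]
Hypothesis ({\bf H}) holds, $q_0\ge3$, and $\cP$ contains a root of unity $\zeta_q$ of order $q$ for every $q\ge q_0$.
\end{enumerate}

\begin{theorem}
\label{thm:Galois}
Under {\rm({\bf H'})}, the set $\cP$ is $M$-symmetric for some $M$.
\end{theorem}

We first check that the deformation is polynomial.
Let $\ord$ be the order of vanishing at $\epsilon=0$.

\begin{lemma}
\label{lem:Polynomial}
Set $\gamma=\min_{2\le n<q_0}(\ord\hat h_n)/n$.
Then $0<\gamma<\infty$ and $\ord\hat h_n\ge\gamma|n|$ for all $n$.
\end{lemma}

\begin{proof}
We prove by induction that $h_j$ is a trigonometric polynomial of degree at most $j/\gamma$.
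Suppose that this holds below order $j$.
Then it also holds for the coefficients of $\xi$ below order $j$, for every $\zeta$.
The coefficient $\xi_j$ enters the term of order $j$ of $h(U)S$ only through a multiple of $\delta\{\xi_j\}$, which has zero average.
So the term of order $j$ of $\mu\{h(U)S\}$ is $\mu\{h_j\}$ plus a polynomial of degree at most $j/\gamma$.

Let $n>j/\gamma$.
If $n\ge q_0$, then $\cO_n(h;\zeta_n)=0$ shows that the $n$-th harmonic of $h_j$ vanishes.
If $n<q_0$, it vanishes by the definition of $\gamma$.
This completes the induction.
Finally, $\gamma=\infty$ would give $h\equiv1$.
\end{proof}

Replacing $\epsilon$ by a power of itself does not change $\cP$, so we can assume that $\gamma\in\Nset$.
Write $\hat h_n=\epsilon^{\gamma|n|}a_n$ with $a_n\in\Cset[[\epsilon]]$, for $|n|\ge2$.
By Lemma~\ref{lem:Obstructions},
\[
\cO_n(h;\zeta)=\epsilon^{\gamma|n|}P_n(\epsilon,a;\zeta),
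\]
where $P_n$ is a power series in $\epsilon$ whose coefficients are polynomials in the $a_j$ over $\Qset(\zeta)$.
For $n>0$, the polynomial $P_n(0,a;\zeta)$ is the obstruction $\cO_n$ of the one-sided series $1+\sum_{j\ge2}a_jz^j$.
It has weight $n$, and it is the sum of $a_n$ and a polynomial in $a_2,\ldots,a_{n-2}$.

Set $b_n=a_n(0)$, and let $k\ge2$ be the least index with $b_k\ne0$.
Then $k<q_0$.
Let $U_\zeta$ and $S_\zeta$ be the series $U$ and $S$ associated with $1+\sum_{j\ge2}b_jz^j$, and set
\[
\cL_\zeta u=S_\zeta\cdot u(U_\zeta),\qquad u\in\Cset[[z]].
\]
By Lemma~\ref{lem:Obstructions}, the differential of $P_N(0,\cdot\,;\zeta)$ at $b$ is $u\mapsto[z^N]\cL_\zeta u$ for $N>0$.
The statements for negative indices are the complex conjugates of these.

We fix a prime $q_*\ge q_0$ and set $K=kq_*$.
The next lemma says that the single caustic $\zeta_{q_*}$ can replace a small proportion of the other linearized equations.
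It is proved in Appendix~\ref{app:Determinant}.

\begin{lemma}
\label{lem:Redundancy}
For every $H\in\Nset$ there is $n_0(H)>\max(H,q_0)$ with the following property.
Let $n\ge n_0(H)$ and $I=\{n,\ldots,n+H\}$, and let $\Omega\subset I$ have at most $H/K$ elements.
If $u\in z^n\Cset[[z]]$ satisfies
\[
[z^N]\cL_{\zeta_N}u=0\quad\forall N\in I\setminus\Omega,\qquad
[z^N]\cL_{\zeta_{q_*}}u=0\quad\forall N\in I\cap q_*\Zset,
\]
then $[z^n]u=0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:Galois}]
Given a prime power $d$, let $\cG_d$ be the group of automorphisms of $\Qset_\infty$ that fix every root of unity whose order is not a multiple of $d$.
We claim that $\cP$ is $\cG_d$-invariant for all but finitely many $d$.

The claim implies the theorem.
Indeed, let $M$ be a common multiple of the exceptional prime powers.
On the roots of unity of a given order, an element of $\Gal(\Qset_\infty/\Qset_M)$ acts as a finite product of its components at the different primes.
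Its component at the prime $\ell$ belongs to $\cG_d$, where $d$ is the least power of $\ell$ that does not divide $M$.

Suppose that the claim is false.
Set $H_r=2Kr$.
We choose exceptional prime powers $q_*<d_1<d_2<\cdots$ such that
\[
\sum_{r\ge1}\frac1{d_r}\le\frac1{2K},\qquad d_r\ge n_0(H_r)+H_r.
\]
Let $\Omega$ be the set of positive multiples of these numbers.
We call \emph{basic} the equations
\[
P_{\pm N}(\cdot\,;\zeta_N)=0\quad(N\ge q_0,\ N\notin\Omega),\qquad
P_{\pm N}(\cdot\,;\zeta_{q_*})=0\quad(N\in q_*\Nset).
\]
They only involve roots of unity whose orders are not in $\Omega$.

Given $n\in\Omega$, let $r$ be the largest index such that $d_r\le n+H_r$.
Then $n\ge n_0(H_r)$.
The interval $[n,n+H_r]$ contains no multiple of $d_j$ with $j>r$, so it contains at most
\[
\sum_{j\le r}(H_r/d_j+1)\le 2r=H_r/K
\]
elements of $\Omega$.
So Lemma~\ref{lem:Redundancy} applies at every $n\in\Omega$, with $H=H_r<n$.

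\emph{Step 1. At $\epsilon=0$, the basic equations have no solution $b'\ne b$ with $b'_n=b_n$ for $|n|<q_0$.}
By symmetry, it suffices to consider positive indices.
Let $n$ be the first one with $b'_n\ne b_n$.
The equation $P_n(0,\cdot\,;\zeta_n)=0$ determines the $n$-th coefficient from the previous ones, so $n\in\Omega$.
A polynomial of weight $N<2n$ is affine in the variables of index at least $n$.
Hence $u=\sum_{j\ge n}(b'_j-b_j)z^j$ satisfies the linearized basic equations for $N\le n+H_r$.
This contradicts Lemma~\ref{lem:Redundancy}.

\emph{Step 2. There is a finite set $\cP_0\subset\cP$ with the following property. If a sequence $a'$ in $\Cset[[\epsilon]]$ satisfies $a'(0)=b$, the basic equations and the equations of all $\zeta\in\cP_0$, then it satisfies the equations of all $\zeta\in\cP$.}
Put $y_n=a'_n-b_n$ and $y_{\rm low}=(y_n)_{|n|<q_0}$.
Each coordinate $y_n$ with $|n|\ge q_0$ is a finite linear combination of differentials of basic equations and of coordinates $y_j$ with $|j|<|n|$.
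This is obvious if $|n|\notin\Omega$, and it is the dual form of Lemma~\ref{lem:Redundancy} if $|n|\in\Omega$.
By induction, suitable finite linear combinations of basic equations take the form
\[
y_n=R_n(\epsilon,y),\qquad |n|\ge q_0,
\]
where $R_n\in\Cset[y][[\epsilon]]$ has no constant term and its linear part only involves $\epsilon$ and $y_{\rm low}$.

This system is a contraction in the adic topology.
So there are series $Y_n\in\Cset[[\epsilon,y_{\rm low}]]$, without constant terms, such that every solution with entries in $\epsilon\Cset[[\epsilon]]$ satisfies $y_n=Y_n(\epsilon,y_{\rm low})$.
We substitute them into the equations of all $\zeta\in\cP$.
The resulting series generate an ideal of the Noetherian ring $\Cset[[\epsilon,y_{\rm low}]]$, so finitely many of them generate it.
These involve a finite set $\cP_0$.

\emph{Step 3. Conclusion.}
Let $F$ be the field generated by the numbers $b_n$ with $|n|<q_0$, and let $F\cap\Qset_\infty\subset\Qset_{M_0}$.
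Take $r$ so large that $d_r$ divides neither $M_0$ nor the order of any element of $\cP_0$.
Every $g\in\cG_{d_r}$ extends to an automorphism of $\Cset$ that fixes $F$.
We apply it to all Taylor coefficients of $a$.

By Lemma~\ref{lem:Obstructions}, the new sequence $a^g$ satisfies the equations of all roots in $g(\cP)$.
These include the basic equations and the equations of $\cP_0$, since $g$ fixes the corresponding roots.
Step~1 gives $a^g(0)=b$.
Step~2 then shows that $a^g$ satisfies the equations of all roots in $\cP$.
Applying $g^{-1}$ and Proposition~\ref{prop:Equivalence}, we get $g^{-1}(\cP)\subset\cP$.
So $d_r$ is not exceptional, which is a contradiction.
\end{proof}

\section{Resonant caustics near a separatrix}
\label{sec:Separatrix}

By a theorem of Moser~\cite{Moser}, near a hyperbolic fixed point with positive multipliers of an analytic area-preserving map $F$ there are analytic area-preserving coordinates in which
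\begin{equation}
\label{eq:Moser}
F(u,v)=\big(\rme^{\nu(E)}u,\rme^{-\nu(E)}v\big),\qquad E=uv,\qquad \nu(0)>0.
\end{equation}
We say that a resonance $p_1/q_1$ of an analytic oval is \emph{simple} when its $p_1/q_1$-periodic points form exactly two orbits, one of them with non-real multipliers, and the other one hyperbolic with $\nu'(0)\ne0$ for $F=f^{q_1}T^{-p_1}$.

\begin{lemma}
\label{lem:Pendulum}
Assume {\rm({\bf H})}.
Suppose that the first nonzero coefficient $h_j$ is a trigonometric polynomial of degree $q_1$.
Then each irreducible fraction $p_1/q_1\in(0,1)$ is a simple resonance of $\Gamma_\epsilon$ for all small $\epsilon\ne0$.
\end{lemma}

\begin{proof}
Set $\omega=2\pi p_1/q_1$, $s=|\epsilon|^{j/2}$ and $\lambda=\cos(\omega/2)+sy$.
The map $f$ is $\Order(s^2)$-close to the circular map $(\varphi,\lambda)\mapsto(\varphi+2\arccos\lambda,\lambda)$, so all $p_1/q_1$-periodic points have $y=\Order(s)$.
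From~\eqref{eq:Map} we get $F={\rm id}+sX+\order(s)$, with all derivatives and for bounded $y$, where
\[
X=2q_1\left(-\frac{y}{\sin(\omega/2)},\ \pm\sin(\omega/2)\,\mu\{h_j'\}(\varphi+\omega/2)\right).
\]
The average $\mu\{h_j\}$ is a nonzero harmonic of frequency $q_1$, so $X$ is a pendulum vector field with $q_1$ saddles and $q_1$ centers.
The implicit function theorem, applied to $(F-{\rm id})/s$, gives the two orbits.

The $3$-jet of $F$ at a hyperbolic point is close to the identity in the Lie group of area-preserving $3$-jets.
So it equals $\exp(sX_s)$, where $X_s$ tends to the $3$-jet of $X$ at a saddle.
Thus $\nu'(0)/s$ tends to the first Birkhoff coefficient of that saddle.
The Hamiltonian of the pendulum has no cubic term there, and its quartic term is a nonzero multiple of $(u+v)^4$ in suitable diagonalizing coordinates.
This contains the monomial $u^2v^2$, so the limit is not zero.
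\end{proof}

\begin{proposition}
\label{prop:Separatrix}
Let $p_1/q_1$ be a simple resonance of an analytic oval.
Suppose that the oval has $p/q$-resonant caustics for infinitely many fractions $p/q$ such that $|pq_1-p_1q|$ is bounded.
Then there is an open interval in which every rational number is the rotation number of a resonant caustic.
\end{proposition}

\begin{proof}
\emph{Step 1. The separatrix.}
We pass to a sequence of periodic graphs $C_j$ for which $|pq_1-p_1q|=P\ge1$ is constant and which converge to an invariant Lipschitz graph $C$.
Its rotation number is $p_1/q_1$, so it contains periodic points.
A point with non-real multipliers cannot lie on $C$, because the forward tangent directions of $C$ at that point would form a closed invariant set contained in an open half-plane.
So the periodic points of $C$ are those of the hyperbolic orbit.

We work in the universal cover and label these points $O_i$, $i\in\Zset$, from left to right.
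The maps $f$ and $T$ shift the label by $p_1$ and $q_1$.
The group that they generate is also generated by $F=f^{q_1}T^{-p_1}$ and a map $G$ such that $G(O_i)=O_{i+1}$.
The map $f^qT^{-p}$ shifts the label by $\pm P$ and is the identity on $C_j$.
Therefore,
\begin{equation}
\label{eq:Relation}
G^P=F^{Q}\quad\mbox{on } C_j
\end{equation}
for some integers $Q=Q_j$ with $|Q_j|\to\infty$.

Since $F$ and $G$ commute, $F$ moves all the arcs of $C$ between consecutive points $O_i$ in the same direction.
Replacing $F$ by its inverse if necessary, we assume that it moves them to the right.
Then $Q_j\to+\infty$.
We also assume that the fractional part $\beta$ of $Q_j/P$ is constant.

\emph{Step 2. The return map.}
We take coordinates~\eqref{eq:Moser} at $O_0$, with signs such that $C$ arrives along the positive $v$-axis and leaves along the positive $u$-axis.
The graphs $C_j$ cannot meet the axes, so they pass through the quadrant $u,v>0$.

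We use the \emph{outgoing} coordinates $(t,E)$ on $u>0$ and the \emph{incoming} coordinates $(t',E)$ on $v>0$, where
\[
t=\frac{\log u}{\nu(E)},\qquad t'=-\frac{\log v}{\nu(E)}.
\]
In both of them $F$ is the unit shift of the time, and the area element is $\nu(E)\rmd t\rmd E$.
In the quadrant we have
\[
t'-t=\cT(E):=-\frac{\log E}{\nu(E)}.
\]

For a large fixed $N$, the map $G^{-1}F^N$ sends a neighborhood of a fundamental segment of the positive $u$-axis into the incoming chart.
We write it in outgoing and incoming coordinates and subtract $N$ from the time.
The result commutes with the unit shift, so it defines an analytic area-preserving map $\Psi=(\Psi_1,\Psi_2)$ on $\Rset\times(-E_1,E_1)$ for some $E_1>0$.
It satisfies $\Psi_2(t,0)=0$ and $\partial_E\Psi_2(t,0)>0$.
For small $E>0$, the action of $G^{-1}$ in outgoing coordinates is represented by
\[
R=\big(\Psi_1-\cT(\Psi_2),\Psi_2\big).
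\]
Each $C_j$ defines an essential $R$-invariant curve in the cylinder $(\Rset/\Zset)\times(0,E_1)$.
By~\eqref{eq:Relation}, $R^P(t,E)=(t-Q,E)$ on this curve.
Our goal is to prove that $\Psi_2\equiv E$.

\emph{Step 3. A family with two parameters.}
Define $E_0$ by $\cT(E_0)=Q/P$, and set $w=E_0Q/P$ and $E=E_0\rme^y$.
Up to an integer shift of $t$, the map $R$ becomes $R_{E_0,w}(t,y)=(t_1,y_1)$, where
\begin{equation}
\label{eq:Scaled}
y_1=y+\log\frac{\Psi_2(t,E)}{E},\qquad
t_1=\Psi_1(t,E)-\beta+W(y_1),
\end{equation}
\[
W(y)=\frac{y}{\nu(E_0\rme^y)}+w\,\frac{\nu(E_0\rme^y)-\nu(E_0)}{E_0\,\nu(E_0\rme^y)}.
\]
From now on $E_0$ and $w$ are independent parameters.
These formulas are analytic at $E_0=0$, and the map preserves the form $\nu(E)\rme^y\rmd t\wedge{\rm d}y$.
The curves $C_j$ give curves of periodic points with rotation number $-\beta$ for a sequence of parameters such that
\begin{equation}
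\label{eq:Sequence}
E_0\to0^+,\qquad w\sim E_0|\log E_0|/\nu(0).
\end{equation}

We need an a priori bound.
As long as $E$ is small, $W(y)$ has the sign of $y$ and $|W(y)|\ge c|y|$ for a fixed $c>0$, in two cases.
The first one is the sequence~\eqref{eq:Sequence}, since then $W=Q/P-\cT$ and $E\cT'(E)\to-1/\nu(0)$ as $E \to 0$.
The second one is $w\nu'(0)\ge0$, since $\nu$ is monotone.
The quantities $\Psi_1-t$ and $y_1-y$ are bounded.
So, along a $P$-periodic orbit with rotation number $-\beta$, the sum of the values of $W$ and the oscillation of $y$ are bounded.
In both cases such an orbit lies in $|y|\le Y$, where $Y$ does not depend on the parameters.

On the annulus $|y|<Y+1$ we have $\partial\Psi_1/\partial y=\Order(E_0)$ and $\partial y_1/\partial y=1+\Order(E_0)$.
Hence, for small $|E_0|$, the map $R_{E_0,w}$ is a twist map there whenever $w$ is small or $w\nu'(0)\ge0$.
In particular, the curves given by $C_j$ are periodic graphs.

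\emph{Step 4. Proof of $\Psi_2\equiv E$.}
Lemma~\ref{lem:Continuation} gives an analytic function $\Phi(t,E_0,w)$ that vanishes along a subsequence of~\eqref{eq:Sequence}.
We claim that $\Phi\equiv0$.
Otherwise, fix $t$ such that $\Phi(t,\cdot,\cdot)\not\equiv0$, and let $l$ be the degree of its first nonzero homogeneous part.
Since $w/E_0\to\infty$, the modulus of that part along the sequence is at least a positive multiple of $E_0^l$.
The remainder is $\Order(w^{l+1})=\order(E_0^l)$, which is a contradiction.

So $R_{E_0,w}$ has a periodic graph for all small $(E_0,w)$.
Fix a small $E_0>0$.
By the last assertion of Lemma~\ref{lem:Continuation} and the a priori bound, it has one for every $w$ with $w\nu'(0)>0$.
On this graph $|t_1-t|\le2$, because its rotation number belongs to $(-1,0]$.
Then~\eqref{eq:Scaled} shows that $W(y_1)$ is bounded uniformly in $w$.
Therefore the graphs converge to $y=0$ as $|w|\to\infty$.
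The first equation in~\eqref{eq:Scaled} does not contain $w$, so in the limit it gives $\Psi_2(t,E_0)=E_0$ for all $t$.

\emph{Step 5. Conclusion.}
Area preservation now gives $\Psi_1=t+c(E)$ for an analytic function $c$.
The identity $\Psi_2\equiv E$ says that the local first integrals at $O_0$ and $O_1$ agree along the arc that joins them.
So $E$ extends to an analytic function near $C$ that is invariant under $f$ and $T$.

Its small positive level sets contain essential invariant closed curves, which follow $C$ on the side of the graphs $C_j$.
In the time parameter of such a curve, $F$ is the translation by $1$ and $G$ is the translation by $\cT(E)-c(E)$.
Hence $f$ is conjugate to a rotation on it, and its rotation number is a nonconstant M\"obius function of $\cT(E)-c(E)$.
This last quantity takes all large values, so the rotation numbers cover an interval.
\end{proof}

\section{Rigidity of deformations of the unit circle}
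\label{sec:Rigidity}

Theorems~\ref{thm:Deformation} and~\ref{thm:Rational} are consequences of the following criterion.

\begin{proposition}
\label{prop:Criterion}
Let $\Gamma_\epsilon$ and $p_1/q_1$ be as in Lemma~\ref{lem:Pendulum}.
Suppose that $\cP$ is $M$-symmetric and contains infinitely many fractions $p/q$ such that $|pq_1-p_1q|$ is bounded.
Then $\cP$ contains all but finitely many rational numbers in $(0,1)$, and every $\Gamma_\epsilon$ is an ellipse.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:Equivalence}, the caustics in $\cP$ exist for all $\epsilon\in J$.
For each small $\epsilon\ne0$, Lemma~\ref{lem:Pendulum} and Proposition~\ref{prop:Separatrix} give an interval with rational endpoints in which all resonant caustics of $\Gamma_\epsilon$ exist.
The same interval $I$ occurs for uncountably many $\epsilon$.
So $I\cap\Qset\subset\cP$, again by Proposition~\ref{prop:Equivalence}.

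Let $p/q$ be irreducible.
We count the integers $p'\in qI$ that are coprime to $q$ and congruent to $p$ modulo $\gcd(q,M)$.
By inclusion and exclusion, there are at least $|I|\phi(q)/M-2^{l}$ of them, where $\phi$ is Euler's function and $l$ is the number of prime divisors of $q$.
This is positive for large $q$.
Then $p/q\in\cP$ by symmetry, which proves the first assertion.

Fix $\epsilon\in J$.
There is $\rho_0>0$ such that $\Gamma_\epsilon$ has a periodic graph $C_\rho$ for every rational $\rho\in(0,\rho_0)$.
These graphs are disjoint, ordered by $\rho$ and locally equi-Lipschitz.
So they have left and right limits at every real $\rho\in(0,\rho_0)$, which are invariant graphs with rotation number $\rho$.

The two limits coincide, by standard facts of Aubry--Mather theory~\cite{Bangert,MF}.
If $\rho$ is irrational, there is at most one invariant graph with that rotation number.
If $\rho$ is rational, the orbits on an invariant graph are minimal, and a minimal orbit with rotation number $\rho$ is periodic or lies in a gap between minimal periodic orbits.
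There are no such gaps, so both limits equal $C_\rho$.

We obtain a continuous and strictly monotone family of invariant graphs indexed by $\rho\in(0,\rho_0)$.
It converges to the grazing circle as $\rho\to0$, because Lazutkin's invariant curves~\cite{Lazutkin} accumulate on that circle.
So Theorem~A applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Deformation}]
If all the curves are circles, there is nothing to prove.
Otherwise, we can assume ({\bf H'}).
By Lemma~\ref{lem:Polynomial}, the first nonzero coefficient $h_j$ is a trigonometric polynomial of some degree $q_1\ge2$.
By Theorem~\ref{thm:Galois}, $\cP$ is $M$-symmetric, so it contains every fraction whose denominator $q\ge q_0$ is coprime to $M$.
Take $q\equiv1$ modulo $Mq_1$ and $p=(q-1)/q_1$.
Then $pq_1-q=-1$, and Proposition~\ref{prop:Criterion} applies with $p_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Rational}]
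We can assume ({\bf H}).
The series $\hat h_l$ belong to $\Qset(\rmi)[[\epsilon]]$ and satisfy $\ord\hat h_l\ge|l|/n$.
So every Taylor coefficient of an obstruction is a polynomial expression in their coefficients, and Lemma~\ref{lem:Obstructions} shows that $\cP$ is $4$-symmetric.
It is also invariant under $p/q\mapsto1-p/q$, so it is $1$-symmetric.
Thus, for infinitely many $q$, it contains all fractions with denominator $q$.

Let $q_1$ be the degree of the first nonzero coefficient $h_j$.
For such a $q$, write $d=\gcd(q,q_1)$, $q=dq'$ and $q_1=dq_1'$.
Set $e=2$ if $q'q_1'$ is odd, and $e=1$ otherwise.
The integer solutions of $pq_1'-p_1q'=e$ form a progression with step $(q',q_1')$, and they satisfy $\gcd(p,q')=\gcd(p_1,q_1')=1$.

Given a prime $\ell$ dividing $d$, the condition $\ell\mid pp_1$ holds on at most two classes of this progression modulo $\ell$.
When $\ell=2$ it holds on just one class, by the choice of $e$.
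So some solution has $\gcd(p,q)=\gcd(p_1,q_1)=1$.
Subtracting a multiple of $(q,q_1)$, we get $0<p_1<q_1$.
Then $0<pq_1-p_1q\le2q_1$, and $0<p<q$ if $q$ is large.
The same $p_1$ occurs for infinitely many $q$, and Proposition~\ref{prop:Criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Monomial}]
For small $\epsilon$, the part of this curve near the unit circle is an analytic deformation.
Its support function satisfies
\[
h^2+(h')^2=1-\epsilon(h\sin\psi+h'\cos\psi)^n.
\]
Solving order by order, we see that it is polynomial with rational coefficients; compare~\cite[Lemma~10]{KR}.
It is not an ellipse for $\epsilon\ne0$, since $x^2$ is not a quadratic function of $y$ on it.
So $\cP$ is finite by Theorem~\ref{thm:Rational}.

An oval has a $p/q$-resonant caustic if and only if each of its points is a vertex of an inscribed polygon of maximal perimeter among those with $q$ sides and $p$ turns~\cite{Bangert,MF}.
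For our family, this is a semialgebraic condition on $\epsilon$ defined over $\Qset$.
If it holds at a transcendental value, it holds on an interval.
Then $p/q\in\cP$ by Proposition~\ref{prop:Equivalence}.
\end{proof}

\section{Nearly circular tables}
\label{sec:Local}

To prove Theorem~\ref{thm:Local}, we show that the ovals in its statement form a real-analytic set of finite dimension.
As in~\cite{ADK}, the $1/q$-resonant caustic controls the $q$-th Fourier coefficient in the Lazutkin parameter.

Let $\varrho=h+h''$.
We rescale the oval so that the Lazutkin parameter $x$, defined by ${\rm d}x=\varrho^{1/3}\rmd\psi$, has period $2\pi$.
Set
\[
m(x)={\rm d}\psi/{\rm d}x=\varrho^{-1/3},\qquad \eta=m-1.
\]
Then $\eta$ has zero mean, and it is $C^6$-small when $h$ is $C^8$-close to one.
Up to a rigid motion, the oval is the curve
\begin{equation}
\label{eq:Curve}
x\mapsto\int_0^x m(y)^{-2}\exp\Big(\rmi\int_0^ym\Big)\rmd y.
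\end{equation}
Conversely, a small real function $\eta$ with zero mean defines an oval if this curve closes up.

A \emph{weight} is an even subadditive function $\varpi:\Zset\to[0,\infty)$ with $\varpi(0)=0$.
We write
\[
|\eta|_{\varpi}=\sup_n\,(1+|n|)^6\rme^{\varpi(n)}|\hat\eta_n|,\qquad
|\eta|_{\varpi,q}=\sup_n\,(1+|n|)^6\rme^{\varpi(n)+|n|/q^2}|\hat\eta_n|.
\]
The following lemma is proved in Appendix~\ref{app:Bifurcation}.

\begin{lemma}
\label{lem:Bifurcation}
There are absolute constants $c,c',C>0$ with the following property.
For every large enough $q$ and every real $\eta$ with $\|\eta\|_{C^4}\le c$ there is a continuous real function $\cB_q(\eta)$ on $\Tset$ such that, if
\[
\Phi_n(\eta)=\frac{n^2-1}{12\rmi n^5}\,[z^n]\cB_q(\eta),\qquad n=\pm q,
\]
then the following statements hold.
\begin{enumerate}[a)]
\item If $\eta$ defines an oval with a $1/q$-resonant caustic, then $\cB_q(\eta)=0$.
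\item $|\Phi_n(\eta)-\Phi_n(\tilde\eta)|\le Cq^{-3}\|\eta-\tilde\eta\|_{C^3}$.
\item For every weight $\varpi$, the Fourier coefficients of $\cB_q$ extend holomorphically to the complex ball $|\eta|_{\varpi,q}<c'$, where
\[
|\Phi_n(\eta)-\hat\eta_n|\le Cq^{-6}\rme^{-\varpi(q)}|\eta|_{\varpi,q}^2.
\]
\item If a real $\eta$ in this ball defines an oval and $\cB_q(\eta)=0$, then the oval has a $1/q$-resonant caustic.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:Local}]
Increasing $q_0$ weakens the hypothesis, so we can assume that $q_0$ is larger than any absolute constant.
Let $\eta$ define an oval as in the statement.

\emph{Step 1. Analyticity.}
Given $L\in\Nset$ and $s\in[0,1]$, set $\varpi(n)=s\min(|n|,L)$ and $N(s)=|\eta|_\varpi$.
This is a finite continuous function of $s$, and $N(0)\le C\|\eta\|_{C^6}$.
For $q\ge q_0$, let $\eta^q$ be the sum of the harmonics of $\eta$ with $|n|\le q^2$.
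Then
\[
|\eta^q|_{\varpi,q}\le\rme N(s),\qquad
\|\eta-\eta^q\|_{C^3}\le Cq^{-4}\rme^{-\varpi(q)}N(s).
\]
We know that $\Phi_{\pm q}(\eta)=0$.
So Lemma~\ref{lem:Bifurcation} gives
\[
|\hat\eta_{\pm q}|\le Cq^{-6}\rme^{-\varpi(q)}\big(N(s)^2+N(s)/q\big)
\]
as long as $N(s)$ is below an absolute constant $c''$.
Adding the harmonics with $|n|<q_0$, we get
\[
N(s)\le\rme^{q_0}N(0)+CN(s)^2+CN(s)/q_0.
\]
If $c''$ is small and $q_0$ is large, then $N(s)\le c''$ implies $N(s)\le2\rme^{q_0}N(0)$.
We take $r$ so small that $2\rme^{q_0}N(0)<c''$.
By continuity, $N(1)\le2\rme^{q_0}N(0)$ for every $L$.

Let $\mathcal{X}$ be the Banach space of functions with zero mean and finite norm $\|\eta\|_{\mathcal{X}}=\sup_n(1+|n|)^6\rme^{|n|}|\hat\eta_n|$.
Letting $L\to\infty$, we find that $\eta\in\mathcal{X}$ and that $\|\eta\|_{\mathcal{X}}$ tends to zero with $r$.

\emph{Step 2. Reduction to finite dimension.}
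We apply part c) of the lemma with $\varpi(n)=(1-q^{-2})|n|$, for which $|\eta|_{\varpi,q}=\|\eta\|_{\mathcal{X}}$.
It shows that
\[
\eta\mapsto\sum_{|n|<q_0}\hat\eta_n\rme^{\rmi nx}+\sum_{|n|\ge q_0}\Phi_n(\eta)\rme^{\rmi nx}
\]
is a bounded holomorphic map from a ball of $\mathcal{X}$ to $\mathcal{X}$.
It preserves real functions, and its differential at zero is the identity.
By the inverse function theorem, the small real solutions of the equations $\Phi_n=0$, $|n|\ge q_0$, form an analytic family $\eta_y$, with $y$ near the origin of $\Rset^{2q_0-2}$.

Let $V$ be the set of those $y$ such that the curve~\eqref{eq:Curve} closes up and $\cB_q(\eta_y)=0$ for all $q\ge q_0$.
All these equations are holomorphic on a common complex neighborhood of the origin, so $V$ is a real-analytic set.
An oval is an ellipse if and only if $m^2=\varrho^{-2/3}$ is a linear combination of $1$, $\cos2\psi$ and $\sin2\psi$.
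This is the equation $(\partial_\psi^3+4\partial_\psi)m^2=0$ with $\partial_\psi=m^{-1}\partial_x$.
So the ellipses form a real-analytic subset $V_0\subset V$.

\emph{Step 3. Conclusion.}
If the theorem is false, the origin belongs to the closure of the semianalytic set $V\setminus V_0$.
The curve selection lemma~\cite{Lojasiewicz} gives an analytic arc $y(\epsilon)$ with $y(0)=0$ and $y(\epsilon)\in V\setminus V_0$ for small $\epsilon>0$.
By analyticity, it lies in $V$ for all small $\epsilon$.
By part d) of the lemma, it defines an analytic deformation of the unit circle in which all $1/q$-resonant caustics with $q\ge q_0$ persist.
This contradicts Theorem~\ref{thm:Deformation}.
\end{proof}

\section{Open problems}
\label{sec:Open}

\subsection{Tables far from the circle}
Is every oval with $1/q$-resonant caustics for all large $q$ an ellipse?
Our method needs a deformation that joins the oval to the circle.
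It does not even give an explicit value of $r$ in Theorem~\ref{thm:Local}.

\subsection{Fewer periods}
A caustic of period $q$ imposes one equation for every $q$ harmonics.
This count suggests that Theorem~\ref{thm:Deformation} may hold whenever the sum of $1/q$ over the persistent caustics diverges.
A proof would need a version of Lemma~\ref{lem:Redundancy} in which many fixed caustics act together.

\subsection{Exceptional caustics}
We do not know whether the finite set of exceptions in Corollary~\ref{cor:Monomial} is empty, as the experiments in~\cite{MRT} indicate.
Nor do we know whether Theorem~\ref{thm:Rational} holds for coefficients in any finitely generated real field.
The set $\cP$ is then still $M$-symmetric, but it might avoid the fractions required by Proposition~\ref{prop:Separatrix}.

\appendix

\section{Proof of Lemma~\ref{lem:Redundancy}}
\label{app:Determinant}

We select a square subsystem and prove that its determinant is not zero.

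\emph{Step 1. The subsystem.}
Let $H'$ maximize the function $x\mapsto x-K\#(\Omega\cap[n,n+x])$ over the integers $-1\le x\le H$.
Its value is $-1$ at $x=-1$ and nonnegative at $x=H$, so $H'\ge0$.
By maximality,
\[
K\#\big(\Omega\cap(n+x,n+H']\big)\le H'-x,\qquad -1\le x\le H'.
\]
Fix a residue class modulo $k$.
Let $e_1>e_2>\cdots$ be the elements of $\Omega\cap[n,n+H']$ in this class.
Let $N_1>N_2>\cdots$ be the multiples of $q_*$ in this class that do not exceed $n+H'$.
They form a progression with step $K$, because $q_*$ is a prime greater than $k$.
Taking $x=e_s-n-1$, we get
\begin{equation}
\label{eq:Matching}
e_s\le n+H'-Ks+1\le N_s.
\end{equation}

The unknowns are the coefficients of $u$ with indices in $[n,n+H']$.
We keep the equations $[z^N]\cL_{\zeta_N}u=0$ for $N\in[n,n+H']\setminus\Omega$.
For each class and each $e_s$, we add the equation $[z^{N_s}]\cL_{\zeta_{q_*}}u=0$.
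This is a square system.

Its entries are
\[
[z^N]\cL_\zeta z^e=[z^{N-e}]\big(S_\zeta\,(U_\zeta/z)^e\big),
\]
and they are polynomials in $e$ once $N-e\le H$ is fixed.
If $\zeta^j\ne1$ for $1\le j\le H$, there are no resonances up to order $H$.
The coefficients of $U_\zeta/z$ and $S_\zeta$ up to that order are then given by fixed rational functions of $\zeta$, with poles only at the excluded roots of unity.
We use them to define $\cL_\zeta$, up to that order, for all other complex $\zeta$.

Thus the determinant has the form $\Delta(n;(\zeta_N))$, where $\Delta$ is polynomial in its first variable and rational in the others.
Its coefficients lie in the finitely generated field $F=\Qset(b_2,\ldots,b_H,\zeta_{q_*})$.
The function $\Delta$ only depends on $H'$, on the set $\Omega-n$ and on the class of $n$ modulo $q_*$.
So there are finitely many such functions for each $H$.

\emph{Step 2. For large $n$, the function $\Delta(n;\cdot)$ is not identically zero.}
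From~\eqref{eq:Linear} we get, when $\zeta^k\ne1$,
\[
U_\zeta=z\big(1+b_k\alpha(\zeta)z^k+\Order(z^{k+1})\big),\qquad
\alpha=kc_k^2-c_1c_k,\qquad c_j=\frac{\zeta^j+1}{\zeta^j-1}.
\]
The function $\alpha$ is not constant, since it has a double pole at $\rme^{2\pi\rmi/k}$.
We give all the variables $\zeta_N$ a common value $\zeta$, which is not a root of unity and satisfies
\[
\kappa:=b_k\big(\alpha(\zeta_{q_*})-\alpha(\zeta)\big)\ne0.
\]
The change of unknowns $u\mapsto\cL_\zeta u$ is triangular with unit diagonal.
It reduces the determinant, up to sign, to the minor of $\cL_{\zeta_{q_*}}\cL_\zeta^{-1}$ with rows $N_s$ and columns $e_s$, taken over all classes.
This operator has the form $u\mapsto\tilde S\cdot u(\tilde U)$, with $\tilde S=1+\Order(z)$ and $\tilde U=z(1+\kappa z^k+\Order(z^{k+1}))$.

We let $n\to\infty$ with the differences $N-n$ and $e-n$ fixed.
After the substitution $z\mapsto n^{-1/k}z$, the series $\tilde S\,(\tilde U/z)^e$ tends to $\exp(\kappa z^k)$ coefficientwise.
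So the entry $(N,e)$, multiplied by $n^{-(N-e)/k}$, tends to $\kappa^l/l!$ if $N-e=lk$ for an integer $l\ge0$, and to zero otherwise.
These factors amount to a scaling of rows and columns.

The limit matrix has one block for each class modulo $k$.
Up to nonzero factors in its rows and columns, that block is the matrix of binomial coefficients $\binom{i_s}{j_{s'}}$, where
\[
i_s=\lfloor(N_s-n)/k\rfloor,\qquad j_s=\lfloor(e_s-n)/k\rfloor.
\]
Both sequences are strictly decreasing, and $0\le j_s\le i_s$ by~\eqref{eq:Matching}.
A binomial determinant with these properties is positive~\cite[Corollary~2]{GV}.
This proves Step~2.

\emph{Step 3. Specialization at the roots of unity.}
The numerator of $\Delta(n;\cdot)$ is a nonzero polynomial over $F$, whose degree is bounded in terms of $H$.
Let $F\cap\Qset_\infty\subset\Qset_{M_0}$.
Given $N\in I$, let $L$ be the product of $M_0$ and all the other elements of $I$.
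Then $\gcd(N,L)\le M_0H^H$.
The field $F\Qset_L$ contains all the other roots, and $\zeta_N$ has degree
\[
\phi(N)/\phi(\gcd(N,L))
\]
over it.
This degree tends to infinity with $n$.
So, for large $n$, the monomials of bounded degree in the roots $\zeta_N$ are linearly independent over $F$.
Hence $\Delta(n;(\zeta_N))\ne0$, and all the unknowns vanish.
\qed

\section{Proof of Lemma~\ref{lem:Bifurcation}}
\label{app:Bifurcation}

All constants below are independent of $q$ and of the weight.

\emph{Step 1. The reflection law.}
For small $d$, the oriented angle between the tangent to the curve~\eqref{eq:Curve} at $x$ and the line through the points $x$ and $x+d$ is
\[
\Theta(x,d)=\frac1{2\rmi}\log\frac{J_+}{J_-},\qquad
J_\pm=\int_0^1m(x+sd)^{-2}\exp\Big(\pm\rmi\int_x^{x+sd}m\Big)\rmd s.
\]
The reflection law at $x$, with neighbors $x+d^+>x>x+d^-$, is $\Theta(x,d^+)+\Theta(x,d^-)=0$.

The inner integral equals $sd\int_0^1m(x+s'sd)\rmd s'$.
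So $\Theta/d$ is obtained from $d$ and from values $m(x+sd)$, $0\le s\le1$, by means of products, convergent power series and integrations in the parameters.
The coefficient of $d$ in $\Theta$ is $m/2$, and that of $d^2$ is $(\frac16-\frac23+\frac12)m'=0$.
Taylor's formula with integral remainder gives
\[
2\Theta(x,d)/m(x)=d+d^3A(x)+d^4B(x,d).
\]
Here $A$ and $B$ are obtained by the same operations from $d$ and from the values $m^{(j)}(x+sd)$ with $j\le3$.
They vanish when $\eta=0$.

Set $\omega=2\pi/q$.
We look for impact points $x=t+\xi(t)$ with $\mu\{\xi\}=0$, so that $d^\pm=\pm\omega+\xi(t\pm\omega)-\xi(t)$.
We take $w=q^4(d^++d^-)$ as the unknown.
It is $q^4$ times the second difference of $\xi$, so it has zero average and determines $\xi$.
The reflection law becomes $w+\cN(\eta,w)=0$, where
\begin{align*}
\cN(\eta,w)={}&wA(x)\big((d^+)^2-d^+d^-+(d^-)^2\big)\\
&+(qd^+)^4B(x,d^+)+(qd^-)^4B(x,d^-).
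\end{align*}

\emph{Step 2. Real functions.}
In the supremum norm, we have $\|\xi\|\le Cq^{-2}\|w\|$ and $\|d^\pm\mp\omega\|\le Cq^{-3}\|w\|$.
So, on the unit ball of real continuous functions $w$ with $\mu\{w\}=0$, both the size of $\cN$ and its Lipschitz constant in $w$ are $\Order(\|\eta\|_{C^4})$.
Moreover, $\cN$ is uniformly Lipschitz in $\eta$ for the $C^3$ norm.
Hence the equation
\begin{equation}
\label{eq:Auxiliary}
w+(1-\mu)\cN(\eta,w)=0
\end{equation}
has a unique solution $w(\eta)$ in that ball when $\|\eta\|_{C^4}$ is small.
We define $\cB_q(\eta)=\mu\{\cN(\eta,w(\eta))\}$.
It is uniformly Lipschitz in $\eta$ for the $C^3$ norm, which proves b).

Suppose that there is a $1/q$-resonant caustic.
It induces an increasing homeomorphism $R$ of the impact points such that $R^q(x)=x+2\pi$.
The inverse of $t=q^{-1}\sum_{j=0}^{q-1}(R^j(x)-j\omega)$ has the form $x=t+\xi(t)$, where $\xi$ is continuous and $\mu\{\xi\}=0$.

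Every orbit has a step $d_j=x_{j+1}-x_j$ not larger than $\omega$.
If $d_j\le2\omega$, then $d_{j+1}\le2d_j$, because the angle of a chord increases with the step.
The reflection law then gives $|d_{j+1}-d_j|\le C\|\eta\|_{C^3}q^{-4}$.
By induction, all $q$ steps are at most $2\omega$ and satisfy this bound.
So $w$ lies in the unit ball and solves $w+\cN(\eta,w)=0$.
This proves a).

\emph{Step 3. Complex functions.}
Consider the norm
\[
\|g\|=C_0\sup_n\,(1+|n|)^3\rme^{\varpi(n)}|\hat g_n|.
\]
For a suitable absolute constant $C_0$, it is submultiplicative and it dominates the $C^1$ norm.
It is invariant under translations.
Since $|\rme^{\rmi n\omega}-1|\ge4/q$ for $n\notin q\Zset$, the condition $\|w\|<1$ gives $\|\xi\|\le q^{-2}/16$ and $\|qd^\pm\|\le C$.

The arguments of $m^{(j)}$ in $\cN$ have the form $t\pm s\omega+\tilde\xi(t)$, where $\tilde\xi$ is a convex combination of $\xi$ and one of its translates.
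The inequality $|n|^l\le l!\,q^{2l}\rme^{|n|/q^2}$ gives, for $j\le3$,
\[
\|\eta^{(j)}(t\pm s\omega+\tilde\xi)\|
\le\sum_{l\ge0}\frac{\|\eta^{(j+l)}\|\,\|\tilde\xi\|^l}{l!}
\le C|\eta|_{\varpi,q}.
\]
Therefore $\cN$ is bounded in this norm when $|\eta|_{\varpi,q}$ is small, $\|w\|<1$ and $q$ is large.
The integrals in the parameters are taken coefficient by coefficient.
Each Fourier coefficient of $\cN$ is holomorphic, so $\cN$ is holomorphic.

We have $\cN(0,w)=0$, so the Schwarz lemma gives $\|\cN\|\le C|\eta|_{\varpi,q}$.
By the Cauchy estimates, \eqref{eq:Auxiliary} is a contraction on $\|w\|\le1/2$ if $|\eta|_{\varpi,q}$ is small.
Its solution is holomorphic in $\eta$, and it agrees with that of Step~2 for real $\eta$.
So $\cB_q$ is bounded and holomorphic on a ball of fixed radius, and
\begin{equation}
\label{eq:Quadratic}
\|\cB_q(\eta)-{\rm d}\cB_q(0)\eta\|\le C|\eta|_{\varpi,q}^2.
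\end{equation}

If $\eta$ is real and $\cB_q(\eta)=0$, then $t+\xi(t)$ is increasing and satisfies the reflection law.
The direction of a chord increases when both of its endpoints advance.
So the corresponding lines form a $1/q$-periodic graph, which proves d).

\emph{Step 4. The linear term.}
The differential ${\rm d}\cB_q(0)$ is the differential at $\eta=0$ of
\[
2q^4\mu\{\Theta(t,\omega)+\Theta(t,-\omega)\},
\]
so it is diagonal in the Fourier basis.
Take the direction $\rme^{\rmi nx}$ with $n=\pm q$, and let $d=\pm\omega$, so that $\rme^{\rmi nd}=1$.
The first variations of $\log J_+$ and $\log J_-$ are $-3\rme^{\rmi nx}/(n+1)$ and $3\rme^{\rmi nx}/(n-1)$.
Hence the variation of $\Theta$ is $3\rmi n\,\rme^{\rmi nx}/(n^2-1)$, and
\[
[z^n]\big({\rm d}\cB_q(0)\eta\big)=\frac{12\rmi n^5}{n^2-1}\,\hat\eta_n.
\]
Together with~\eqref{eq:Quadratic}, this proves c).
\qed

\begin{thebibliography}{99}

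\bibitem{AMS}
M.-C. Arnaud, J.~E. Massetti and A.~Sorrentino,
On the fragility of periodic tori for families of symplectic twist maps,
\emph{Adv. Math.} 429 (2023), 109175.

\bibitem{ADK}
A.~Avila, J.~De~Simoi and V.~Kaloshin,
An integrable deformation of an ellipse of small eccentricity is an ellipse,
\emph{Ann. of Math.} 184 (2016), 527--558.

\bibitem{Bangert}
V.~Bangert,
Mather sets for twist maps and geodesics on tori,
\emph{Dynamics Reported} 1 (1988), 1--56.

\bibitem{Bialy}
M.~Bialy,
Convex billiards and a theorem by E.~Hopf,
\emph{Math. Z.} 214 (1993), 147--154.

\bibitem{BM17}
M.~Bialy and A.~E. Mironov,
Angular billiard and algebraic Birkhoff conjecture,
\emph{Adv. Math.} 313 (2017), 102--126.

\bibitem{BM22}
M.~Bialy and A.~E. Mironov,
The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables,
\emph{Ann. of Math.} 196 (2022), 389--413.

\bibitem{BMMT}
A.~Bolsinov, V.~Matveev, E.~Miranda and S.~Tabachnikov,
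Open problems, questions, and challenges in finite-dimensional integrable systems,
arXiv:1804.03737.

\bibitem{Cyr}
V.~Cyr,
A number theoretic question arising in the geometry of plane curves and in billiard dynamics,
\emph{Proc. Amer. Math. Soc.} 140 (2012), 3035--3040.

\bibitem{FS}
C.~Fierobe and A.~Sorrentino,
On the existence of periodic invariant curves for analytic families of twist maps and billiards,
preprint, 2024.

\bibitem{GV}
I.~Gessel and G.~Viennot,
Binomial determinants, paths, and hook length formulae,
\emph{Adv. Math.} 58 (1985), 300--321.

\bibitem{Huang}
G.~Huang,
Interior caustics and rigidity near noncircular ellipses,
arXiv:2610.24848.

\bibitem{HKS}
G.~Huang, V.~Kaloshin and A.~Sorrentino,
Nearly circular domains which are integrable close to the boundary are ellipses,
\emph{Geom. Funct. Anal.} 28 (2018), 334--392.

\bibitem{KK}
V.~Kaloshin and C.~E. Koudjinan,
Non co-preservation of the $1/2$ \& $1/(2l+1)$-rational caustics along deformations of circles,
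arXiv:2107.03499.

\bibitem{KS}
V.~Kaloshin and A.~Sorrentino,
On the local Birkhoff conjecture for convex billiards,
\emph{Ann. of Math.} 188 (2018), 315--380.

\bibitem{KR}
C.~E. Koudjinan and R.~Ram{\'\i}rez-Ros,
High-order persistence of resonant caustics in perturbed circular billiards,
\emph{Ergodic Theory Dynam. Systems}, arXiv:2503.07488.

\bibitem{Koval}
I.~Koval,
Local strong Birkhoff conjecture and local spectral uniqueness of almost every ellipse,
\emph{Invent. Math.} (2026).

\bibitem{Lazutkin}
V.~F. Lazutkin,
The existence of caustics for a billiard problem in a convex domain,
\emph{Math. USSR-Izv.} 7 (1973), 185--214.

\bibitem{Lojasiewicz}
S.~{\L}ojasiewicz,
\emph{Ensembles semi-analytiques}, IH\'ES, 1965.

\bibitem{MRT}
P.~Mart{\'\i}n, R.~Ram{\'\i}rez-Ros and A.~Tamarit-Sariol,
Exponentially small asymptotic formulas for the length spectrum in some billiard tables,
\emph{Exp. Math.} 25 (2016), 416--440.

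\bibitem{MF}
J.~N. Mather and G.~Forni,
Action minimizing orbits in Hamiltonian systems,
Lecture Notes in Math. 1589, Springer, 1994, 92--186.

\bibitem{Moser}
J.~Moser,
The analytic invariants of an area-preserving mapping near a hyperbolic fixed point,
\emph{Comm. Pure Appl. Math.} 9 (1956), 673--692.

\bibitem{OAI1}
OpenAI,
Continuous phase foliations create analytic caustic collars,
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI2}
OpenAI,
Rigidity of smooth billiards with a continuous caustic collar,
preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{RR}
R.~Ram{\'\i}rez-Ros,
Break-up of resonant invariant curves in billiards and dual billiards associated to perturbed circular tables,
\emph{Phys. D} 214 (2006), 78--87.

\bibitem{Zhang}
J.~Zhang,
Coexistence of period 2 and 3 caustics for deformative nearly circular billiard maps,
\emph{Discrete Contin. Dyn. Syst.} 39 (2019), 6419--6440.

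\end{thebibliography}

\end{document}
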